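# The branching set of optimal sets for the second Dirichlet eigenvalue has codimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** An optimal set for $\lambda_2+\Lambda|\cdot|$ in a box $D\subset\mathbb R^d$ consists of two phases, whose boundaries may touch and then separate. We prove that the set of points where they separate has Hausdorff dimension at most $d-2$, and is finite if $d=2$. Hence the free boundary is real analytic outside a closed set of dimension at most $d-2$. We also prove that it is $C^{1,1/2}$ at the branching points. The main step is a strong unique continuation theorem for the symmetric two-phase Bernoulli problem in every dimension.

## 1. Introduction

Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded open set of class $C^{1,\beta}$, and let $\Lambda>0$. Let $\Omega$ minimize $\lambda_2(\Omega)+\Lambda|\Omega|$ among open, or quasi-open, subsets of $D$.

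### Known results

Mazzoleni, Trey and Velichkov [MTV], building on [DSV1], proved that $\Omega$ agrees almost everywhere with a disjoint union of open sets $\Omega_+\cup\Omega_-$ having the same second eigenvalue. Each $\partial\Omega_\pm$ is $C^{1,\alpha}$, for some $\alpha>0$, outside a closed set $\mathrm{Sing}$ of one-phase points, of dimension at most $d-d^*$. Here $d^*\in\{5,6,7\}$ is the critical dimension of the one-phase problem. The recent preprint [O] shows that $d^*=7$; we do not use this.

These results give no bound on the **branching set**
$$\mathrm{Br}=\{X\in\partial\Omega_+\cap\partial\Omega_-:\ \partial\Omega_+\neq\partial\Omega_-\text{ in every neighborhood of }X\}.$$
For two general $C^{1,\alpha}$ hypersurfaces it can have positive $\mathcal H^{d-1}$ measure.

The underlying local problem is the following. The function $u$ is continuous, the sets $\Omega_\pm=\{\pm u>0\}$ are $C^{1,\alpha}$ domains with boundaries $\Sigma_\pm$, $u$ is $C^{1,\alpha}$ up to the boundary in each of them, and
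$$\begin{cases}
Lu:=\Delta u+\lambda u=0&\text{in }\Omega_+\cup\Omega_-,\\
|\nabla u^\pm|=1&\text{on }\Sigma_\pm\setminus\Sigma_\mp,\\
|\nabla u^+|=|\nabla u^-|\ge1&\text{on }\Sigma_+\cap\Sigma_-.
\end{cases}\tag{1.1}$$

The best previous bounds on $\mathrm{Br}$ concern harmonic functions ($\lambda=0$).

- For $d=2$, $\mathrm{Br}$ is locally finite. This is due to De Philippis, Spolaor and Velichkov [DSV2], and to Ferreri, Spolaor and Velichkov [FSV2] for unequal Bernoulli constants. The proofs use conformal methods specific to the plane.
- For $d\ge3$, Ferreri, Spolaor and Velichkov [FSV1] proved $\dim_{\mathcal H}\mathrm{Br}\le d-2$ *assuming* that an analytic hypersurface separates the two phases.

For almost-minimizers, or with $C^\infty$ weights, the branching set can be fractal [DEST, FSV2].

### New results

**Theorem 1.** *Let $\Omega_\pm$ be the two phases of an optimal set, as above.*

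1. *$\mathrm{Br}$ is a compact subset of $D$ and $\dim_{\mathcal H}\mathrm{Br}\le d-2$.*
2. *The free boundaries $D\cap\partial\Omega_\pm$ are real analytic outside the closed set $\mathrm{Br}\cup\mathrm{Sing}$, which has dimension at most $d-2$. They are $C^{1,1/2}$ near $\mathrm{Br}$.*
3. *If $d=2$, then $\mathrm{Br}$ is finite, and $\partial\Omega_+\cap\partial\Omega_-$ is a finite union of points, arcs and closed curves.*

This follows from a local theorem which does not use minimality. For a solution of (1.1) put
$$S=\{X\in\Sigma_+\cap\Sigma_-:|\nabla u^\pm(X)|=1\},$$
and let $S^\circ$ be its interior relative to $\Sigma_+$. By continuity of the gradients, $\mathrm{Br}\subset S\setminus S^\circ$.

At $X_0\in S$ we use *adapted coordinates* $X=(x,x_d)$, in which $X_0=0$ and $\nabla u(0)=e_d$. Locally $\Omega_+=\{x_d>h_+(x)\}$ and $\Omega_-=\{x_d<h_-(x)\}$. Set
$$g=h_+-h_-,\qquad \mu(x)=\tfrac12\big(|\nabla u^\pm|^2(x,h_\pm(x))-1\big).$$
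By (1.1), $\mu$ does not depend on the sign, and $g\ge0$, $\mu\ge0$, $g\mu=0$.

**Theorem 2.** *Let $d\ge2$, $\lambda\in\mathbb R$, and let $u$ solve (1.1) in an open set.*

(a) *If $g$ and $\mu$ vanish to infinite order at a point of $S$, they vanish identically near it.*

(b) *$\dim_{\mathcal H}(S\setminus S^\circ)\le d-2$. If $d=2$, this set is locally finite.*

(c) *$\Sigma_\pm$ are locally $C^{1,1/2}$, and so is $u$ in each closed phase.*

Parts (a) and (b) are the main contribution. For $\lambda=0$ and equal Bernoulli constants they remove the separation hypothesis of [FSV1]. For $\lambda\ne0$ they are, to my knowledge, new even in the plane. Part (c) is the analogue of results of Chang-Lara and Savin [CS] and of Ferreri and Velichkov [FV] for related problems.

Both (b) and (c) are sharp for (1.1); compare [DSV2]. Let $F(\zeta)=\int_0^\zeta e^{i\sqrt\sigma}\,d\sigma$ on a small upper half-disc. Take $u^+=\operatorname{Im}F^{-1}$, reflect oddly across the real axis, and add $d-2$ dummy variables. This solves (1.1) with $\lambda=0$ and $h_\pm\sim\pm\frac23(x_1)_+^{3/2}$.

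### The idea for (a)

We regard the thin region between the phases as a layer of dipoles of density $g\ge0$. Removing the dipoles in $\{|x|\lesssim a\}$ gives a function $V_a$ that is analytic near $0$. We show that a high radial Taylor coefficient of the Bernoulli defect of $V_a$ is essentially monotone in $a$. This bounds the negative moments of $g$ and forces $g=0$ near $0$.

Positivity is used as in Pringsheim's theorem on power series. We also use Lelong's cell of harmonicity, and a contour estimate in the style of Flajolet and Odlyzko's singularity analysis. The link with the thin obstacle problem in Sections 4 and 5 comes from [CS, DSV1].

## 2. Closing the gap

We may assume $\alpha<1/2$. In Sections 2 and 3, the constants $c,C$ depend only on $d$ and $\alpha$. We write $B_r,B_r',\mathbb B_r,\mathbb B_r'$ for balls in $\mathbb R^d,\mathbb R^{d-1},\mathbb C^d,\mathbb C^{d-1}$. The dot product is always complex bilinear.

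### Hodograph transform

For $t\ne0$ define $w(x,t)$ by $u(x,w(x,t))=t$. For functions of $(x,t)$, gradients and the Hölder norms $\|\cdot\|_{k,\alpha}$ are taken separately on the two sides of $\{t=0\}$, and $[\cdot]$ is the jump across this plane. Divergences are taken in distributions across the plane. Put
$$\mathcal A(p)=\Big(\frac{p'}{p_d},\ \frac12-\frac{1+|p'|^2}{2p_d^2}\Big)=p-e_d+\mathcal R(p),\qquad \mathcal R(p)=O(|p-e_d|^2).$$
Then $\mathcal A(\nabla w)=(-\nabla_xu,\frac12(1-|\nabla u|^2))$, and the chain rule gives
$$\operatorname{div}\mathcal A(\nabla w)=\lambda t,\qquad [w]=g,\qquad \mathcal A_d(\nabla w)=-\mu\ \text{ on }\{t=0\}.\tag{2.1}$$

Call $u$ **$\eta$-flat** if $|\lambda|\le\eta$ and $\|w-t\|_{1,\alpha;B_8}\le\eta$. In adapted coordinates, $u_r(X)=u(rX)/r$ is $O(r^\alpha)$-flat. Throughout, $\eta$ is small.

### Complex extension

For $|\lambda|\le1$, $L$ has a fundamental solution $\Gamma(X)=\gamma(X\cdot X)$, with $L\Gamma=\delta_0$, of the form
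$$\gamma(Q)=Q^{1-d/2}A(\lambda Q)+\lambda^{d/2-1}B(\lambda Q)\log Q.$$
Here $A,B$ are entire and $B=0$ for odd $d$. On bounded subsets of the slit plane $\mathbb C\setminus(-\infty,0]$,
$$|\gamma(Q)|\le C|Q|^{(1-d)/2},\qquad|\gamma^{(k)}(Q)|\le C_k|Q|^{1-d/2-k}\quad(k\ge1).\tag{2.2}$$

Suppose $LV=0$ in $B_4$. Writing $V=\Gamma*L(\chi V)$ with a cutoff $\chi=1$ on $B_3$, we see that $V$ extends holomorphically to $\mathbb B_2$ and is bounded there by $C\|V\|_{L^1(B_4)}$. If $|\lambda|+\|V-x_d\|_{L^1(B_4)}\le C\eta$, comparison with $\sin(\sqrt\lambda x_d)/\sqrt\lambda$ gives $|V-z_d|\le C\eta$ on $\mathbb B_2$. Then $\{V=0\}$ is a holomorphic graph $z_d=h(z)$ over $\mathbb B'_{3/2}$, and we define the **defect**
$$\mathcal NV(z)=\tfrac12(\nabla V\cdot\nabla V-1)(z,h(z)).$$
For two such solutions, on $\mathbb B'_{3/2}$,
$$|\mathcal NV|\le C\eta,\qquad|\mathcal NV-\mathcal NV'|\le C\|V-V'\|_{L^1(B_4)}.\tag{2.3}$$

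**Lemma 3.** *Let $u$ be $\eta$-flat and write $\|g\|_1=\int_{B_8'}g$. There is a solution $V$ of $LV=0$ in $B_4$, with hodograph transform $w-q$, such that $\|q\|_{1,\alpha}\le C\eta$ and:*

(i) $\|q\|_{L^1(B_8)}+\|u-V\|_{L^1(B_4)}\le C\|g\|_1$;

(ii) $\big|\langle Lu,\varphi\rangle-\int g\,\partial_d\varphi(x,0)\,dx\big|\le C\eta\|g\|_1\|\varphi\|_{C^3}$ *for $\varphi\in C_c^3(B_4)$;*

(iii) $\|q\|_{1,\alpha;B_{1/2}}\le C\big(\|g\|_1+\|\mathcal NV\|_{C^\alpha(B_1')}\big)$.

*Proof.* Let $j$ and $G$ be compactly supported in $B_7'$ and $B_7$. The problem
$$\operatorname{div}(\nabla q+G)=F\ \text{ in }B_8,\qquad[q]=j,\qquad q=0\ \text{ on }\partial B_8$$
splits into a Neumann problem for the even part of $q$ and a Dirichlet problem for its odd part. So it has a unique solution, and Schauder theory gives
$$\|q\|_{1,\alpha}\le C(\|j\|_{C^{1,\alpha}}+\|G\|_{0,\alpha}+\|F\|_\infty).$$

Fix $\chi\in C_c^\infty(B_7)$ equal to $1$ on $B_6$. The contraction principle gives $q$, zero on $\partial B_8$, with $\|q\|_{1,\alpha}\le C\eta$, $[q]=\chi g$ and
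$$\operatorname{div}(A\nabla q)=0,\qquad A=I+\chi\int_0^1D\mathcal R(\nabla w-s\nabla q)\,ds.$$
The matrix $A$ is symmetric and $\|A-I\|_{0,\alpha}\le C\eta$.

In $B_6$ the function $W=w-q$ has no jump and solves $\operatorname{div}\mathcal A(\nabla W)=\lambda t$. Its tangential derivatives and its flux are continuous across the plane. Hence $W\in C^{1,\alpha}$, and so $W$ is smooth. It is therefore the hodograph transform of a solution $V$. Moreover,
$$(A\nabla q)_d=\mathcal NV-\mu\quad\text{on }B_1'.\tag{2.4}$$

For $F\in L^\infty(B_8)$ solve $\operatorname{div}(A\nabla\psi)=F$ and $\Delta\psi_0=F$, with zero jump and zero boundary values. Then $\|\psi-\psi_0\|_{1,\alpha}\le C\eta\|F\|_\infty$. Integration by parts gives
$$\int qF=-\int\chi g\,(A\nabla\psi)_d\,dx=-\int\chi g\,\partial_t\psi_0\,dx+O(\eta\|g\|_1\|F\|_\infty).\tag{2.5}$$
In particular $\|q\|_{L^1}\le C\|g\|_1$. For $F$ supported in $B_4$, the layer-cake formula gives
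$$\int(u-V)F=-\iint\int_{W(x,t)}^{w(x,t)}F(x,y)\,dy\,dx\,dt.$$
This proves (i). For $F=L\varphi$ the right side equals $-\int q\Delta\varphi+O(\eta\|q\|_{L^1}\|\varphi\|_{C^3})$. Now (2.5) with $\psi_0=\varphi$ gives (ii).

For (iii), put $G=(A-I)\nabla q-\mathcal NV(x)e_d$. Then $\nabla q+G$ is divergence free, with flux $-\mu$ on the plane. On each half-ball subtract a solution $q_1$ of $\operatorname{div}(\nabla q_1+G)=0$ with zero flux on the plane and $\|q_1\|_{1,\alpha;B_{3/4}}\le C\|G\|_{0,\alpha;B_1}$. The even part of $q-q_1$ is harmonic. The odd part solves the thin obstacle problem with obstacle $-[q_1]/2$.

For $\alpha<1/2$, the interior $C^{1,\alpha}$ norm of such a solution is bounded by its $L^2$ norm plus the $C^{1,\alpha}$ norm of the obstacle [RS]. Thus
$$\|q\|_{1,\alpha;B_{1/2}}\le C\big(\|q\|_{L^\infty(B_1)}+\eta\|q\|_{1,\alpha;B_1}+\|\mathcal NV\|_{C^\alpha(B_1')}\big).$$
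The scaled inequality holds on all smaller balls centered on the plane or disjoint from it. The standard interpolation and absorption argument, together with (i), gives (iii). ∎

## 3. Unique continuation: proof of Theorem 2(a)

Assume that $g$ and $\mu$ vanish to infinite order at $0$, in adapted coordinates, and that $u$ is $\eta$-flat. Since $g\ge0$ is $C^{1,\alpha}$,
$$g_*:=g+|\nabla g|\le Cg^{\alpha/2}\quad\text{on }B_4'.$$
Fix $m=d+10$ and $K=d+2m+2$.

**Proposition 4.** *There is $\eta=\eta(d,\alpha)>0$ with the following property. Let $\tau\ge1/\eta$ be an even integer, $\delta=1/\tau$, and $b\in[\frac18,\frac14]$. If*
$$g_*(y)\le\eta\big(\delta|y|+(|y|-b)_+\big)^K\quad\text{on }B_4',\tag{3.1}$$
*then $g_*(y)\le C(|y|/b)^{c\tau}$ for $|y|\le b$.*

*Proof of Theorem 2(a).* Take a large even integer $\tau_0$ and set
$$\tau_j=4^j\tau_0,\qquad b_0=\tfrac14,\qquad b_{j+1}=b_j-2\tau_j^{-1/2}\ge\tfrac18.$$
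Since $g_*$ vanishes to infinite order, (3.1) holds for $(\tau_0,b_0)$ after replacing $u$ by $u_r$ with $r$ small.

Suppose it holds for $(\tau_j,b_j)$. If $b_j-\tau_j^{-1/2}\le|y|<4$, then
$$|y|/\tau_j+(|y|-b_j)_+\le|y|-b_{j+1}.$$
If $|y|\le b_j-\tau_j^{-1/2}$, the proposition gives, for $\tau_0$ large,
$$g_*(y)\le C|y|^Ke^{-c\sqrt{\tau_j}}\le\eta(|y|/\tau_{j+1})^K.$$
So (3.1) holds for every $j$, and $g=0$ on $B'_{1/8}$. Then $u$ is $C^1$ near $0$ and solves $Lu=0$ there. Thus $\mu$ is analytic near $0$ and vanishes identically. ∎

The rest of this section proves Proposition 4. The constants are independent of $\tau$, $b$, $\eta$ and the parameter $a$ below.

### Step 1. Removing the inner sources

Let $\nu$ be the measure $Lu$ restricted to $\{|y|<4\}$. By (1.1), it is the difference of the surface measures of the two graphs:
$$\langle\nu,\varphi\rangle=\int_{B_4'}\Big(\varphi(y,h_+)\sqrt{1+|\nabla h_+|^2}-\varphi(y,h_-)\sqrt{1+|\nabla h_-|^2}\Big)dy.$$
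Hence
$$|\langle\nu,\varphi\rangle|\le C\int_{B_4'}\Big(\int_{h_-}^{h_+}|\partial_d\varphi|\,dy_d+|\nabla g|\,|\varphi(y,h_-)|\Big)dy.\tag{3.2}$$
The function $U=u-\Gamma*\nu$ solves $LU=0$ in $B_4$, and $\|U-x_d\|_{L^1(B_4)}\le C\eta$. So $|U-z_d|\le C\eta$ on $\mathbb B_2$.

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. For $0<a\le b$ put
$$\chi_a(y)=\chi\big(\tau\log(|y|/a)\big),\qquad\Theta_a(y)=-\chi'\big(\tau\log(|y|/a)\big)\ge0,$$
$$V_a=u-\Gamma*(\chi_a\nu)=U+\Gamma*((1-\chi_a)\nu).$$
On the support of $\chi_a$, (3.1) gives $g_*\le C\eta(\delta|y|)^K$. We use (3.2) and the inequality $\int_E|X-Y|^{1-d}dY\le C|E|^{1/d}$ to get
$$\|u-V_a\|_{L^\infty(B_4)}\le C(\delta a)^3,\qquad|V_a(0)|+|\nabla V_a(0)-e_d|\le C\eta a^2.\tag{3.3}$$
The same argument gives $\|u-V_a\|_\infty=O(a^N)$ for every $N$ as $a\to0$.

In Steps 1–3 we fix $a$ and rescale by it. Put $V(Z)=V_a(aZ)/a$ and $\varepsilon=\eta a$. Let $\tilde h_\pm,\tilde g,\tilde\nu$ be the objects associated with $u_a$, and let $\tilde\Gamma(Z)=a^{d-2}\Gamma(aZ)$. A *source* is a point $Y=(y,y_d)$ with $e^{2\delta}\le|y|\le4/a$ and $\tilde h_-(y)\le y_d\le\tilde h_+(y)$. Square roots have nonnegative real part.

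Let $\mathcal O\subset\overline{\mathbb B_2}$ be compact and convex, with $0\in\mathcal O$. Suppose that
$$\operatorname{Re}\sqrt{(Z-Y)\cdot(Z-Y)}\ge\tfrac12(|y|-1)\quad\text{for all }Z\in\mathcal O\text{ and all sources }Y.\tag{3.4}$$
Then $V$ is holomorphic near $\mathcal O$ and
$$|D^k(V-z_d)|\le C\varepsilon\quad\text{on }\mathcal O,\qquad0\le k\le m.\tag{3.5}$$
Indeed, in the original variables (3.1) gives $g_*(y)\le C\eta(|y|-a)^K$ for $|y|\ge ae^{2\delta}$. By (2.2) and (3.4), the derivatives of the kernel up to order $m+1$ are at most $C(|y|-a)^{-K}$. So (3.2) gives $|D^kV_a|\le C\eta$ on $a\mathcal O$ for $2\le k\le m$. Together with (3.3), this proves (3.5).

Apply this first to the real cylinder $\overline{B_1'}\times[-1,1]$. There $\{V=0\}$ is the graph of a function $h$ with $\|h\|_{C^m}\le C\varepsilon$. Let $\mathbb S=\partial B_1'$, with counting measure if $d=2$. By (3.3),
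$$|\tilde h_\pm(y)-h(\omega)|\le C\eta(\delta+|y-\omega|)\qquad(\omega\in\mathbb S).\tag{3.6}$$

### Step 2. Holomorphic curves in $\{V=0\}$

For $\omega\in\mathbb S$ put $X(\omega)=(\omega,h(\omega))$. Let $E(\omega)$ be the vector tangent to the graph of $h$ at $X(\omega)$, orthogonal to $X(\mathbb S)$, and of the form
$$E(\omega)=(\omega+\beta(\omega),E_d(\omega)),\qquad\beta(\omega)\perp\omega.$$
Thus $\omega+\beta$ is parallel to $(I+\nabla h\otimes\nabla h)^{-1}\omega$. So $\beta=O(\varepsilon^2)$ and $E_d=O(\varepsilon)$ in $C^{m-1}$. From now on,
$$\mathcal O=\big\{Z\in\overline{\mathbb B_2}:\ (\operatorname{Re}Z-X(\omega))\cdot E(\omega)+|\operatorname{Im}Z\wedge E(\omega)|\le0\ \text{ for all }\omega\in\mathbb S\big\}.$$
This set is compact and convex, and it contains $\mathbb B_{1/2}$.

For real vectors $P,R,e$ with $|e|=1$ we have
$$\operatorname{Re}\sqrt{(P+iR)\cdot(P+iR)}\ge P\cdot e-|R\wedge e|.$$
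To see this for $R\neq0$, write the root as $\sigma+it|R|$. The component of $P$ along $R$ is $\sigma t$, and its orthogonal component has squared length $(\sigma^2+|R|^2)(1-t^2)$. Cauchy–Schwarz then gives $P\cdot e\le(\sigma^2+|R\wedge e|^2)^{1/2}$.

Consequently, for $Z\in\mathcal O$, real $Y$ and $\omega\in\mathbb S$,
$$|E(\omega)|\operatorname{Re}\sqrt{(Z-Y)\cdot(Z-Y)}\ge(Y-X(\omega))\cdot E(\omega).\tag{3.7}$$
Taking $\omega=y/|y|$ and using (3.6) gives (3.4). Hence (3.5) holds on $\mathcal O$.

Define the half-ellipse
$$\mathcal E=\{s=\xi+i\vartheta:\ \xi\ge0,\ \xi^2+(1+a^2)\vartheta^2\le1\}.$$

**Claim.** *Fix $C_1$ and let $\eta$ be small depending on $C_1$. Let $s\in\mathcal E$ and*
$$Z=X(\omega)+(s-1)E(\omega)+(R',R_d),\qquad|R'|\le C_1\varepsilon^2|s-1|^2,\quad|R_d|\le C_1\varepsilon|s-1|^2.$$
*Then $Z\in\mathcal O$.*

Let $\omega'\in\mathbb S$ make an angle $\psi\in[0,\pi]$ with $\omega$, and put $p=1-\xi\cos\psi$. Then
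$$(1-\xi)+|s-1|^2+\psi^2\le Cp.$$
The orthogonality in the definition of $E$ gives
$$(X(\omega)-X(\omega'))\cdot E(\omega')=\cos\psi-1+O(\varepsilon^2\psi^2).$$
Also $E(\omega)\cdot E(\omega')=\cos\psi+O(\varepsilon^2)$. Therefore
$$(\operatorname{Re}Z-X(\omega'))\cdot E(\omega')=-p+O(\varepsilon^2p).$$
The part of $\operatorname{Im}Z\wedge E(\omega')$ not involving $e_d$ is $\vartheta\,\omega\wedge\omega'+O(\varepsilon^2p)$. The remaining, orthogonal, part is $O(\varepsilon p)$. Finally,
$$(1+a^2)\vartheta^2\sin^2\psi\le(1-\xi^2)\sin^2\psi=p^2-(\xi-\cos\psi)^2\le p^2.$$
So the expression defining $\mathcal O$ is at most $p\big((1+a^2)^{-1/2}-1+C\varepsilon^2\big)$, with $C$ depending on $C_1$. This is nonpositive because $\varepsilon=\eta a$. The claim follows.

Now set
$$z(s,\omega)=s\,\frac{\omega+(s-1)\beta(\omega)}{\sqrt{1+(s-1)^2|\beta(\omega)|^2}}=\omega+(s-1)(\omega+\beta)+O(\varepsilon^2|s-1|^2).$$
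For $s\in\mathcal E$, the point $Z^0=(z(s,\omega),h(\omega)+(s-1)E_d)$ lies in $\mathcal O$. Taylor's formula at $X(\omega)$ and (3.5) give $|V(Z^0)|\le C_0\varepsilon|s-1|^2$. By the claim, the complex $z_d$-disc of radius $2C_0\varepsilon|s-1|^2$ about $Z^0$ lies in $\mathcal O$. The map $z_d\mapsto z_d-V(z,z_d)$ is a contraction of this disc. We obtain a point
$$Z(s,\omega)\in\mathcal O\cap\{V=0\}\quad\text{lying above }z(s,\omega).$$

This is the only zero of $V$ in its fiber of $\mathcal O$, by convexity and (3.5). Hence it depends continuously on $(s,\omega)$, and it is real for real $s$. By the implicit function theorem it is holomorphic in $s$ near $\mathcal E$, and $Z-(s\omega,0)=O(\varepsilon)$ in $C^{m-1}(\mathcal E\times\mathbb S)$.

For real $s$, the map $\omega\mapsto z(s,\omega)/s$ is a diffeomorphism of $\mathbb S$. Its Jacobian $J(s,\omega)$ is holomorphic in $s$, and $J=1+O(\varepsilon^2)$ in $C^{m-2}$. Let $F$ be holomorphic near $\mathcal O$ and put $f(x)=F(x,h(x))$. Then
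$$\bar f(s):=\int_{\mathbb S}f(s\omega)\,d\omega=\int_{\mathbb S}F(Z(s,\omega))J(s,\omega)\,d\omega\qquad(0\le s\le1).\tag{3.8}$$
The right side extends $\bar f$ holomorphically to a neighborhood of $\mathcal E$. Since $\bar f$ is even, it extends to a neighborhood of the full ellipse $\mathcal E\cup(-\mathcal E)$.

For a function $f$ analytic near $0\in\mathbb R^{d-1}$, define
$$Tf=\text{the coefficient of }\zeta^\tau\text{ in }\int_{\mathbb S}f\big((\zeta+\zeta^3)\omega\big)\,d\omega.$$
This functional does not depend on $a$. Define $\varrho=\varrho(a)>0$ by $\varrho+\varrho^3=a$, and put
$$s(\theta)=(\varrho e^{i\theta}+\varrho^3e^{3i\theta})/a.$$
Then $|as(\theta)|^2=a^2-4\varrho^4\sin^2\theta$ and $|\operatorname{Im}as(\theta)|\le(\varrho+3\varrho^3)|\sin\theta|$. Since $(1+\varrho^2)(1+3\varrho^2)\le2$, the curve $s(\theta)$ lies in the ellipse, and in $\mathcal E$ for $|\theta|\le\pi/2$. By convexity the whole disc $|\zeta|\le\varrho$ is mapped into the ellipse.

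For $f$ as in (3.8), Cauchy's formula therefore gives
$$T[f(\cdot/a)]=\frac{\varrho^{-\tau}}\pi\int_{-\pi/2}^{\pi/2}\bar f(s(\theta))e^{-i\tau\theta}\,d\theta.\tag{3.9}$$
Here the integrand is $\pi$-periodic because $\tau$ is even.

### Step 3. The contribution of one source

The derivative of $\mathcal N$ at $V$ in a direction $\dot V$ is the restriction to $\{V=0\}$ of
$$\mathcal D\dot V=\nabla V\cdot\nabla\dot V-\frac{\nabla V\cdot\nabla\partial_dV}{\partial_dV}\,\dot V.$$
Define
$$M(s,Y)=\int_{\mathbb S}\big(\mathcal D\tilde\Gamma(\cdot-Y)\big)(Z(s,\omega))\,J\,d\omega,\qquad\Psi(Y)=\frac1\pi\int_{-\pi/2}^{\pi/2}M(s(\theta),Y)e^{-i\tau\theta}d\theta.$$
By (3.9), $\Psi$ is real.

**Lemma 5.** *There is $c_1=c_1(d)\in(0,\frac12]$ such that the following holds for small $\eta$. Let $\omega_0\in\mathbb S$ and rotate so that $\omega_0=e_1$. Let*
$$Y=X(e_1)+\delta\hat Y,\qquad1\le\hat y_1\le4,\quad|\hat Y-\hat y_1e_1|\le c_1.$$
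*Then $|D^j\Psi(Y)|\le C\tau^j$ for $0\le j\le3$, and $\partial_d\Psi(Y)\le-c\tau$.*

*Proof.* Put $Q=(Z(s,\omega)-Y)\cdot(Z(s,\omega)-Y)$. By (3.7), $\operatorname{Re}\sqrt Q\ge\delta/2$. Set
$$\ell=\delta+|s-1|,\qquad\mathsf r=(\ell^2+|\omega-e_1|^2)^{1/2}.$$
We first prove
$$|\partial_sD_Y^jM(s,Y)|\le C\ell^{-2-j}\qquad(s\in\mathcal E,\ 0\le j\le3).\tag{3.10}$$

*Nondegeneracy of $Q$.* We have $|Z-Y|\le C\mathsf r$ and $|\nabla_\omega^iQ|\le C\mathsf r^{2-i}$. Let $\rho=1+\delta\hat y_1$, so that $|s-\rho|\asymp\ell$. Let $\psi$ be the angle between $\omega$ and $e_1$, and put
$$Q_0=(s-\rho)^2+s\rho|\omega-e_1|^2=(s-\rho e^{i\psi})(s-\rho e^{-i\psi}).$$
Then
$$|Q-Q_0|+\mathsf r|\nabla_\omega(Q-Q_0)|\le C(\eta+c_1)\mathsf r^2.$$
If $|s|\le\frac12$ or $\psi\ge2\pi/3$, then $|Q_0|\ge\frac14$. Otherwise, $|Q_0|$ can be small compared with $\mathsf r^2$ only if $\psi\asymp\ell$, and in that case $|\nabla_\omega Q_0|\asymp\ell$. So for small $c_1$ and $\eta$ there is $c_2>0$ such that
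$$|Q|\le2c_2\mathsf r^2\quad\Longrightarrow\quad\mathsf r\le C\ell\ \text{ and }\ |\nabla_\omega Q|\ge c\ell.\tag{3.11}$$
For $d=2$ the inequality on the left never holds.

*Proof of (3.10).* By (2.2), the differentiated integrand is a finite sum of terms $P(\omega)F(Q)$. In each term $F$ is holomorphic in the slit plane, and for some $p\in(0,\frac d2+4]$,
$$|F(Q)|\le C|Q|^{-p},\qquad|\nabla_\omega^iP|\le C\mathsf r^{2p-d-j-i}\quad(i\le d+5).$$
Terms containing the undifferentiated kernel carry a factor $O(a)$, and $|a\tilde\Gamma|\le C|Q|^{(1-d)/2}$, so they have this form too.

Split each integral with a smooth cutoff in $|Q|/\mathsf r^2$. The part where $|Q|\ge c_2\mathsf r^2$ is at most
$$C\int_{\mathbb S}\mathsf r^{-d-j}\,d\omega\le C\ell^{-2-j}.$$
On the other part (3.11) applies. Let $N=d+5$ and consider the $N$-fold primitive
$$F_N(Q)=\frac1{(N-1)!}\int_{\ell^2}^Q(Q-\sigma)^{N-1}F(\sigma)\,d\sigma.$$
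Integrating along the real axis to $|Q|$ and then along a circular arc gives $|F_N(Q)|\le C\ell^{2N-2p}$ for $|Q|\le C\ell^2$. Moreover,
$$F(Q)=\Big(\frac{\nabla_\omega\bar Q\cdot\nabla_\omega}{|\nabla_\omega Q|^2}\Big)^NF_N(Q).$$
Integrate by parts $N$ times. Each integration costs a factor $C\ell^{-2}$, so this part is at most
$$C\ell^{d-2}\,\ell^{2p-d-j}\,\ell^{-2N}\,\ell^{2N-2p}=C\ell^{-2-j}.$$
This proves (3.10).

*The limit as $\eta\to0$.* Take any sequence of admissible data with $\eta\to0$, hence $\delta\to0$. Along a subsequence, $s'(0)/i\to c_*\in[1,2]$. Fix $t\in\mathbb R$, take $s=s(\delta t)$, and put $\sigma=ic_*t$.

Write $\omega=e_1+\delta(0,v)+O(\delta^2)$ with $v\in\mathbb R^{d-2}$. For bounded $v$,
$$(Z-Y)/\delta\to(\sigma,v,0)-\hat Y,\qquad\partial_sZ\to e_1,$$
and $Q/\delta^2$ stays in a compact subset of the slit plane. For $R\gg1+|t|$, the region $|\omega-e_1|\ge R\delta$ contributes $O(R^{-2})$ to $\delta^{2+j}\partial_sD_Y^jM$, by (3.11).

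It follows that $\delta^2\partial_sM\to\partial_\sigma M_\infty$ in $C^3$ with respect to $\hat Y$, where
$$M_\infty(\sigma,\hat Y)=\int_{\mathbb R^{d-2}}\partial_d\Gamma_0\big((\sigma,v,0)-\hat Y\big)\,dv$$
and $\Gamma_0$ is the Newtonian kernel. For real $\sigma<1$ this integral is the planar dipole kernel. By analytic continuation, for $\operatorname{Re}\sigma<1$,
$$M_\infty=-\frac{\hat y_d}{2\pi\big((\hat y_1-\sigma)^2+\hat y_d^2\big)}=-\frac1{2\pi}\int_0^\infty e^{(\sigma-\hat y_1)k}\sin(k\hat y_d)\,dk.$$

By periodicity we may integrate by parts in $\theta$ without boundary terms:
$$\Psi=\frac1{\pi i}\int_{|t|\le\pi\tau/2}\delta^2\partial_sM(s(\delta t),Y)\,s'(\delta t)\,e^{-it}\,dt.$$
By (3.10), the integrand and its first three $\hat Y$-derivatives are at most $C(1+|t|)^{-2}$. Dominated convergence and Fourier inversion give
$$\Psi\to\frac1\pi\int_{\mathbb R}M_\infty(ic_*t,\hat Y)e^{-it}\,dt=-\frac1{\pi c_*}e^{-\hat y_1/c_*}\sin(\hat y_d/c_*)$$
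in $C^3$ with respect to $\hat Y$. The $\hat y_d$-derivative of this limit is at most a negative absolute constant. Since the sequence was arbitrary, the lemma follows. ∎

### Step 4. A differential inequality

Let $I(a)=T(\mathcal NV_a)$, where $\mathcal NV_a=(\mathcal NV)(\cdot/a)$ near $0$. The function $I$ is smooth on $(0,b]$. Since $a\partial_aV_a=-\tau\,\Gamma*(\Theta_a\nu)$, formula (3.9) gives
$$aI'(a)=-\tau\varrho(a)^{-\tau}\langle\tilde\nu,\Theta_1\Psi\rangle.$$

Let $r=c_1\delta/8$. Cover the shell $\{e^{2\delta}\le|y|\le e^{3\delta}\}$ by balls $B_r'(y_i)$ centered in it, such that the balls $B_{8r}'(y_i)$ have bounded overlap. Take a subordinate partition of unity $\phi_i(y)$ with $|D^j\phi_i|\le Cr^{-j}$.

Rescale $u_a$ by $r$ about $Y_i=(y_i,\tilde h_+(y_i))$. The result is $C\eta$-flat, because (3.1) gives $\tilde g(y_i)\le C\eta r$. By (3.6), Lemma 5 applies throughout $B_{4r}(Y_i)$.

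Apply Lemma 3(ii) to $\phi_i\Theta_1\Psi$, multiplied by a cutoff in $y_d$ that equals $1$ near the two graphs. We obtain
$$-\langle\tilde\nu,\phi_i\Theta_1\Psi\rangle\ge c\tau\int\tilde g\,\phi_i\Theta_1-C\eta\tau\int_{B'_{8r}(y_i)}\tilde g.$$
The sign $g\ge0$ is essential here. Sum over $i$ and return to the original variables. With $\mathsf w(a)=\varrho(a)^{-\tau}a^{-d}$ and $A_a=\{ae^\delta\le|y|\le ae^{4\delta}\}$, this gives
$$aI'(a)\ge\tau^2\,\mathsf w(a)\int g\,\big(c\,\Theta_a-C\eta\mathbf 1_{A_a}\big)\,dy.\tag{3.12}$$

### Step 5. Conclusion

By (3.5), (3.8) and (3.9), $|I(b)|\le C\mathsf w(b)$.

We claim that $I(a)\to0$ as $a\to0$, with $\tau$ fixed. On the positive phase of $u_a$ in the unit cylinder, $u_a-V$ is bounded in $C^{1,\alpha}$ and is $O(a^N)$ for every $N$. By interpolation its gradient is also $O(a^N)$ for every $N$. Hence
$$\mathcal NV=\mu(a\,\cdot)+O(a^N)=O(a^N)\quad\text{on }B'_{1/2}.$$
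Since $\mathcal NV$ is holomorphic and uniformly bounded on $\mathbb B'_{1/4}$, interpolation shows that each of its derivatives at $0$ is $O(a^N)$ for every $N$. This proves the claim.

Since $\frac13\le d\log\varrho/d\log a\le1$, we have $\mathsf w(a)\asymp\mathsf w(|y|)$ on $A_a$. Also,
$$\int_0^b\Theta_a(y)\frac{da}a=\delta\quad(0<|y|\le b),\qquad\int_0^b\mathbf 1_{A_a}(y)\frac{da}a\le3\delta\,\mathbf 1_{\{|y|\le be^{4\delta}\}}.$$
Integrating (3.12) against $da/a$ gives
$$c\int_{|y|\le b}g\,\mathsf w(|y|)\,dy\le C\mathsf w(b)+C\eta\int_{|y|\le be^{4\delta}}g\,\mathsf w(|y|)\,dy.$$
Both integrals are finite, because $g$ vanishes to infinite order. The shell $b\le|y|\le be^{4\delta}$ contributes at most $C\mathsf w(b)$. For small $\eta$ the rest of the last integral is absorbed. Therefore
$$\int_{B_r'}g\le C\frac{\mathsf w(b)}{\mathsf w(r)}\le C(r/b)^{\tau/3}\qquad(r\le b).$$
Since $g$ is $1$-Lipschitz and $g(0)=0$, we have $(\sup_{B_r'}g)^d\le C\int_{B_r'}g$. Together with $g_*\le Cg^{\alpha/2}$, this proves Proposition 4. ∎

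## 4. The dimension bound: proof of Theorem 2(b)

### The thin obstacle problem

Let $\mathcal P$ be the set of nonzero harmonic functions $v$ on $\{t>0\}$, of polynomial growth and $C^1$ up to the boundary, such that
$$v\ge0,\qquad v_t\le0,\qquad vv_t=0\quad\text{on }\{t=0\}.$$
Put $H_v(\rho)=\sup_{B'_\rho}(2v-\rho v_t)$.

Solutions of this problem satisfy local $C^{1,1/2}$ estimates. Their Almgren frequency is nondecreasing, and it is constant only for homogeneous solutions [PSU, Chapter 9]. For $v\in\mathcal P$, let $\kappa_0\le\kappa_\infty<\infty$ be the limits of the frequency at radius $0$ and $\infty$. We need three facts.

**(P1)** *The ratio $\log H_v(\rho)/\log\rho$ tends to $\kappa_0$ as $\rho\to0$, and to $\kappa_\infty$ as $\rho\to\infty$.*

Indeed, $H_v(\rho)$ is comparable to the $L^2$ average of $v$ on the half-sphere of radius $\rho$. The upper bound follows from doubling and the $C^1$ estimate. The lower bound follows from compactness and uniqueness for the Cauchy problem.

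**(P2)** *Call $\kappa>0$ forbidden if $\kappa\in2\mathbb N+\frac12$, or if $d=2$ and $2\kappa\notin\mathbb Z$. For forbidden $\kappa$, no $v\in\mathcal P$ satisfies $H_v(\rho)\le C\rho^\kappa$ for all $\rho>0$.*

By (P1), such a $v$ would be $\kappa$-homogeneous. Franceschini and Savin [FrS] proved that no homogeneity lies in an interval $(2k,2k+1)$. For $d=2$, a homogeneous solution satisfies a Dirichlet or Neumann condition on each half-line, which forces $2\kappa\in\mathbb Z$.

**(P3)** *The set $S(v)=\{x:v(x,0)=v_t(x,0)=0\}$ has dimension at most $d-2$.*

The relative boundary of the contact set has dimension at most $d-2$ [FoS]. In the interior of the contact set, $v_t$ is analytic by odd reflection. It is not identically zero on any component, by Cauchy uniqueness.

### Blow-ups

Fix $X_0\in S\setminus S^\circ$ and use adapted coordinates. Constants may now depend on $u$ and $X_0$. Choose $r_0$ so that Lemma 3 applies to $u_r$ for $r\le r_0$. For $r\le8r_0$ put
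$$H(r)=\sup_{B_r'}(g+r\mu).$$
This function is positive, continuous and nondecreasing. By Theorem 2(a),
$$\kappa_*:=\sup\{\kappa:H(r)=O(r^\kappa)\}<\infty.$$

**Lemma 6.** *Suppose that $r_j\to0$ and $H(Rr_j)\le C_0R^\kappa H(r_j)$ for $1\le R\le8r_0/r_j$. Then there is $v\in\mathcal P$ such that, along a subsequence and locally uniformly,*
$$\frac{g(r_jx)}{H(r_j)}\to2v(x,0),\qquad\frac{r_j\mu(r_jx)}{H(r_j)}\to-v_t(x,0).$$
*In particular, $H(\rho r_j)/H(r_j)\to H_v(\rho)$ for every $\rho>0$.*

*Proof.* Let $V^r,q^r$ be given by Lemma 3 for $u_r$, and put $f^r=\mathcal NV^r$. Fix an integer $N>\max(\kappa,1)$.

By Lemma 3(i), $V^r$ and $2V^{2r}(\cdot/2)$ differ by at most $CH(16r)/r$ in $L^1(B_4)$. So (2.3) and Cauchy's estimates give
$$\|D^Nf^r\|_{L^\infty(\mathbb B_1')}\le2^{-N}\|D^Nf^{2r}\|_{L^\infty(\mathbb B_1')}+CH(16r)/r.\tag{4.1}$$
Taylor's formula gives
$$\|f^r\|_{C^1(\mathbb B_1')}\le C\big(\|f^r\|_{L^\infty(B'_{1/2})}+\|D^Nf^r\|_{L^\infty(\mathbb B_1')}\big).$$
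By (2.4), interpolation and Lemma 3(i), for every $\sigma>0$,
$$\|f^r\|_{L^\infty(B'_{1/2})}\le\sigma\|q^r\|_{1,\alpha;B_{1/2}}+C_\sigma H(8r)/r.$$
Combine the last two inequalities with Lemma 3(iii), take $\sigma$ small, and iterate (4.1). This yields
$$\|q^r\|_{1,\alpha;B_{1/2}}+\|f^r\|_{L^\infty(\mathbb B_1')}\le Cr^N+\frac Cr\sum_{k\ge0,\ 2^kr\le r_0}2^{-kN}H(2^{k+3}r).$$

The hypothesis with $R=8r_0/r_j$ gives $H(r_j)\ge cr_j^\kappa$. So for $r=Rr_j$, with $R\ge1$ fixed, the right side is at most $CR^{\kappa-1}H(r_j)/r_j$.

Divide $q^r$ and $f^r$ by $H(r_j)/r_j$, and pass to subsequential limits $q$ and $f$. Since the flatness tends to zero, $q$ is harmonic off the plane. By (2.4), the normalized gap and $\mu$ converge to $[q]$ and $f-q_t$.

The series
$$P=\sum_{k\ge0}\frac{t^{2k+1}}{(2k+1)!}(-\Delta_x)^kf$$
defines an odd harmonic function on a fixed ball $B_c$. It satisfies $P_t(\cdot,0)=f$ and $|P|\le CR^{\kappa-1}$. Thus $v(X)=R\,(q_{\rm odd}-P)(X/R)$ is harmonic on $B_{cR}\cap\{t>0\}$, is bounded there by $CR^\kappa$, and has the asserted Cauchy data.

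Take a diagonal subsequence over $R\in\mathbb N$. The resulting functions agree by Cauchy uniqueness. The limit $v$ is nonzero because $H_v(1)=1$. ∎

### Doubling at all scales

Let $\kappa>\kappa_*$ be forbidden and put $F(r)=H(r)r^{-\kappa}$. Call $r$ a *record* if $F(r)=\max_{[r,8r_0]}F$. Since $F$ is unbounded, records accumulate at $0$.

We claim that there is $c>0$ such that each sufficiently small record $r$ has another record in $[cr,r/2]$. Otherwise there are records $r_j\to0$ with no record in $[r_j/j,r_j/2]$. Then $F\le2^\kappa F(r_j)$ on $[r_j/j,8r_0]$. Lemma 6 produces $v\in\mathcal P$ with $H_v(\rho)\le(2\rho)^\kappa$ for all $\rho$, contradicting (P2).

So every interval $[cr,r]$ with $r$ small contains a record. Since $H$ is nondecreasing,
$$H(Rr)\le CR^\kappa H(r)\qquad(1\le R\le8r_0/r).\tag{4.2}$$
Lemma 6 therefore applies along **every** sequence $r_j\to0$.

### Dimension

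Suppose $\mathcal H^s(S\setminus S^\circ)>0$ for some $s>d-2$. By the density theorem for Hausdorff content [Fe, 2.10.19], there are $X_0\in S\setminus S^\circ$ and $r_j\to0$ with
$$\mathcal H^s_\infty(S\cap B_{r_j}(X_0))\ge cr_j^s.$$
Let $v$ be a blow-up along $r_j$. By the uniform convergence in Lemma 6, the sets $r_j^{-1}(S-X_0)\cap\overline{B_1}$ eventually lie in any given neighborhood of $(S(v)\cap\overline{B_1'})\times\{0\}$. This compact set is $\mathcal H^s$-null by (P3), a contradiction.

### The planar case

Let $d=2$. The forbidden exponents are dense, so (4.2) shows that every blow-up has $\kappa_\infty\le\kappa_*$.

Suppose that a blow-up along $r_j$ has $\kappa_0<\kappa_*$. Choose a forbidden $\kappa\in(\kappa_0,\kappa_*)$. Then $F(r)=H(r)r^{-\kappa}\to0$ as $r\to0$. Let $s_j$ maximize $F$ on $(0,r_j]$. By (P1), $F(s_j)/F(r_j)\to\infty$, and hence $r_j/s_j\to\infty$. A blow-up $v$ along $s_j$ then satisfies $H_v(\rho)\le\rho^\kappa$ for all $\rho$, contradicting (P2).

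So every blow-up is homogeneous, and $S(v)\subset\{0\}$ by (P3). If points $X_j\in S\setminus\{X_0\}$ converged to $X_0$, a blow-up along $|X_j-X_0|$ would have $1$ or $-1$ in $S(v)$. Thus every point of the closed set $S\setminus S^\circ$ is isolated. ∎

## 5. Optimal regularity: proof of Theorem 2(c)

Away from $S$, equation (2.1) holds locally either without a jump or with zero flux on both sides. So $u$ is piecewise smooth there.

Suppose that $u$ is locally $C^{1,\beta}$ in each closed phase, with $0<\beta<\frac12$. We improve $\beta$ to $\beta'=\min(\frac12,\frac32\beta)$. Finitely many repetitions then prove (c).

Use adapted coordinates at $X_0\in S$. The constants below are locally uniform in $X_0$. Put $q=w-t$, and let $|q|_r$ be its $L^2$ average on $B_r$. By (2.1), $\nabla q+G$ is divergence free with flux $-\mu$, where
$$G=\mathcal R(\nabla w)-\tfrac\lambda2t^2e_d=O(|X|^{2\beta}).$$

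Let $v^r$ minimize the piecewise Dirichlet energy in $B_r$ among functions with boundary values $q$ and nonnegative jump. Adding the variational inequalities for $q$ and $v^r$, and using Poincaré's inequality, gives
$$|q-v^r|_r\le Cr^{1+2\beta}.$$
The even part of $v^r$ is harmonic, and its odd part solves the thin obstacle problem. By Almgren's monotonicity, $\log|v^r|_\rho$ is convex in $\log\rho$; here we use that sums and integrals preserve log-convexity.

Put
$$r_k=2^{-k}r_0,\qquad a_k=r_k^{-1-\beta'}|q|_{r_k},\qquad e_k=\log\frac{1+a_{k+1}}{1+a_k}.$$
Adding $1$ preserves log-convexity, and $\log(1+\cdot)$ is $1$-Lipschitz. Comparison with $v^{r_k}$ therefore gives
$$e_{k+1}\ge e_k-C2^{-k\beta/2}.$$
The $e_k$ are bounded above, so they converge to some $e_\infty$, and $e_k\le e_\infty+C2^{-k\beta/2}$.

Suppose $e_\infty>0$. Then $a_k\to\infty$ and $|q|_{r_{k+1}}/|q|_{r_k}\to2^{-\kappa}$ for some $\kappa$ with $1+\beta\le\kappa<\frac32$. The functions $v^{r_k}(r_k\,\cdot)/|q|_{r_k}$ subconverge locally in $B_1$ to a piecewise $C^{1,1/2}$ function $v$ with $|v|_{2^{-i}}=2^{-i\kappa}$ for all $i\ge1$. This is impossible, since $1<\kappa<\frac32$.

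Hence $e_\infty\le0$. Summing the bounds on $e_k$ gives, locally uniformly in $X_0$,
$$|q|_r\le Cr^{1+\beta'}.\tag{5.1}$$

In the original variables $q=x_d-u$. So (5.1) bounds the distance from $u$ to its linear approximation at $X_0$. Comparing two such approximations gives
$$|\nabla u(X_0)-\nabla u(X_1)|\le C|X_0-X_1|^{\beta'}\qquad(X_0,X_1\in S).$$

Now let $X\in\overline{\Omega_\pm}$ have small distance $r>0$ from $S$, attained at $X_0$. In the hodograph coordinates at $X_0$, take the ball of radius $r/4$ about the image of $X$. Its intersection with $\{t=0\}$ is connected and avoids $\{g=\mu=0\}$. So it lies in $\{g>0\}$ or in $\{\mu>0\}$.

In this ball, $q$ solves $\operatorname{div}\mathcal A(e_d+\nabla q)=\lambda t$ either with zero flux or without a jump. Schauder estimates and (5.1) give
$$|\nabla u(X)-\nabla u(X_0)|+r|D^2u(X)|\le Cr^{\beta'}.$$
The last two estimates show that $\nabla u$ is $C^{\beta'}$ in each closed phase. Since $\nabla u\ne0$ on $\Sigma_\pm$, these hypersurfaces are $C^{1,\beta'}$. ∎

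## 6. Proof of Theorem 1

Besides the main theorem of [MTV], we use the following facts from its proof (Sections 3, 4 and 7 of the arXiv version).

- We have $\Omega_\pm=\{\pm u>0\}$ for a Lipschitz function $u$ with $-\Delta u=\lambda_2(\Omega)u$ in both phases.
- The set $\partial\Omega_+\cap\partial\Omega_-$ does not meet $\partial D$.
- After multiplying $u^+$ and $u^-$ by suitable positive constants, $|\nabla u|=1$ on the one-phase free boundaries in the viscosity sense. With this normalization, every blow-up at a two-phase point is a linear function of slope at least $1$.

By Schauder theory, $u$ is $C^{1,\alpha}$ up to the regular boundary of each phase. So $u$ solves (1.1) in $D\setminus\mathrm{Sing}$, with $\lambda=\lambda_2(\Omega)$.

The set $\mathrm{Br}$ is a compact subset of $D\setminus\mathrm{Sing}$ and is contained in $S\setminus S^\circ$. Theorem 2 gives the dimension bound, finiteness for $d=2$, and the $C^{1,1/2}$ regularity.

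Near a two-phase point outside $\mathrm{Br}$, $u$ is a $C^1$ solution of $Lu=0$ with nonzero gradient, so its zero set is analytic. Near a regular one-phase point in $D$, the free boundary is smooth by (2.1), and analytic by Kinderlehrer and Nirenberg [KN].

Finally, let $d=2$. Then $\partial\Omega_+$ is a compact $C^1$ one-dimensional manifold. Its closed subset $\partial\Omega_+\cap\partial\Omega_-$ has finite relative boundary $\mathrm{Br}$. It is therefore a finite union of points, arcs and closed curves. ∎

## References

- [CS] H. Chang-Lara, O. Savin, *Boundary regularity for the free boundary in the one-phase problem*, Contemp. Math. 723 (2019).
- [DEST] G. David, M. Engelstein, M. Smit Vega Garcia, T. Toro, *Branch points for (almost-)minimizers of two-phase free boundary problems*, arXiv:2204.05367.
- [DSV1] G. De Philippis, L. Spolaor, B. Velichkov, *Regularity of the free boundary for the two-phase Bernoulli problem*, Invent. Math. 225 (2021).
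- [DSV2] G. De Philippis, L. Spolaor, B. Velichkov, *(Quasi-)conformal methods in two-dimensional free boundary problems*, J. Eur. Math. Soc.
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [FoS] M. Focardi, E. Spadaro, *On the measure and the structure of the free boundary of the lower dimensional obstacle problem*, Arch. Ration. Mech. Anal. 230 (2018).
- [FrS] F. Franceschini, O. Savin, *A note on the frequency gaps between integers in the thin obstacle problem*, arXiv:2412.13425.
- [FSV1] L. Ferreri, L. Spolaor, B. Velichkov, *On the boundary branching set of the one-phase problem*, arXiv:2407.15230.
- [FSV2] L. Ferreri, L. Spolaor, B. Velichkov, *Fine structure of the two-phase Bernoulli free boundaries in 2D*, arXiv:2604.23843.
- [FV] L. Ferreri, B. Velichkov, *A one-sided two phase Bernoulli free boundary problem*, arXiv:2309.01749.
- [KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).
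- [MTV] D. Mazzoleni, B. Trey, B. Velichkov, *Regularity of the optimal sets for the second Dirichlet eigenvalue*, Ann. Inst. H. Poincaré Anal. Non Linéaire 39 (2022), 529–573; arXiv:2010.00441.
- [O] OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint, September 2026.
- [PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.
- [RS] A. Rüland, W. Shi, *Optimal regularity for the thin obstacle problem with $C^{0,\alpha}$ coefficients*, Calc. Var. PDE 56 (2017); arXiv:1610.07961.
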